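\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\S}{\mathbf{S}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\gen}{\operatorname{genus}}

\title{Minimal surfaces of fixed genus in $3$-manifolds with a stable $2$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Riemannian metric on a closed orientable $3$-manifold with $\pi_2\neq0$ admits infinitely many closed embedded minimal surfaces of the same genus. On any closed orientable $3$-manifold, so does every metric with a strictly stable minimal $2$-sphere. For a generic metric, every stable minimal $2$-sphere is the normalized limit of embedded minimal surfaces of fixed genus whose area and Morse index tend to infinity.
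\end{abstract}

\maketitle

\section{Introduction}

A question going back to Pitts and Rubinstein \cite{PR} asks whether, for a generic metric on a closed $3$-manifold, the genus of an embedded minimal surface bounds its Morse index. In positive scalar curvature, the known obstructions appear at a strictly stable $2$-sphere. Colding and De Lellis \cite{CD} found catenoidal necks piling up on such a sphere, and Calle and Lee \cite{CaL} found cylinders with boundary in $\S^2\times\S^1$ that spiral into one like a pair of helicoids. Both examples use specially chosen metrics with symmetries. We show that no choice of metric is needed: the presence of the sphere is enough. Unless we say otherwise, minimal surfaces are closed, connected and embedded, and the genus of a non-orientable surface is its number of cross-caps.

In positive Ricci curvature there are no stable spheres, the genus bounds the area \cite{CW,YY}, and the minimal surfaces of a given genus form a compact space \cite{CS}. This space is finite when the metric is bumpy, that is, when no closed immersed minimal surface has a nonzero Jacobi field. Bumpy metrics are generic \cite{W91,W17}.

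Without curvature assumptions, there are open sets of metrics with stable surfaces of fixed genus and unbounded area \cite{CM,Dean,Kr}, and particular metrics with surfaces of fixed genus and unbounded index \cite{CH,HNR}. Recently Qiu and Yin \cite{QY} used gluing to produce minimal spheres of unbounded index in the double cover of $\mathbf{RP}^3$, for all metrics near a model metric. For generic metrics, Song and Zhou \cite{SZ} showed that minimal surfaces of unbounded area and index concentrate along every two-sided stable surface, but their theorem gives no bound for the genus.

Our first result requires neither genericity nor closeness to a model.

\begin{theorem}\label{thm1}
Let $(M,g)$ be a closed orientable Riemannian $3$-manifold. Suppose that $\pi_2(M)\ne0$, or that $M$ contains a strictly stable minimal sphere, or a minimal projective plane with strictly stable double cover. Then $M$ contains infinitely many minimal surfaces of the same genus. More precisely, at least one of the following holds:
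\begin{enumerate}
\item there are infinitely many minimal spheres or projective planes;
\item there is a sequence of minimal surfaces $\Sigma_n$ of fixed genus whose areas tend to infinity.
\end{enumerate}
If $g$ is bumpy, then (2) holds. If $g$ has positive scalar curvature, the Morse indices of the surfaces in (2) tend to infinity.
\end{theorem}

A closed $3$-manifold with positive scalar curvature is not aspherical \cite{GL}, so it has $\pi_2\neq0$ if its fundamental group is infinite. Hence, among closed orientable $3$-manifolds that admit positive scalar curvature, only the spherical space forms carry even one metric with finitely many minimal surfaces of each genus.

For generic metrics we can locate the surfaces, and we need no curvature assumption to control the index. We write $|\Sigma|$ for the area of $\Sigma$.

\begin{theorem}\label{thm2}
Let $M$ be a closed orientable $3$-manifold. For a residual set of smooth metrics on $M$ the following holds. If $\Gamma$ is any stable minimal sphere, or any minimal projective plane with stable double cover, then there are minimal surfaces $\Sigma_n\subset M\backslash\Gamma$ of fixed genus such that:
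\begin{enumerate}
\item the area and the Morse index of $\Sigma_n$ tend to infinity;
\item $\Sigma_n/|\Sigma_n|$ converges to $\Gamma/|\Gamma|$ as varifolds;
\item the curvature of $\Sigma_n$ blows up in every neighborhood of $\Gamma$.
\end{enumerate}
\end{theorem}

When $\pi_2(M)\neq0$ such a $\Gamma$ always exists, so the index bound fails generically. Meeks' Finite Genus Finite Index Conjecture \cite[Conjecture 3.26]{Me} asserts that a generic metric has no stable minimal sphere if and only if genus bounds index in the universal cover. Qiu and Yin \cite{QY} showed that the absence of stable spheres is not sufficient. Lifting the surfaces of Theorem~\ref{thm2} proves that it is necessary whenever $\pi_1(M)$ is finite.

The genus that we obtain depends on the metric. We do not identify the type of the singularities that form on $\Gamma$, and we do not know whether alternative (1) of Theorem~\ref{thm1} can be dropped for metrics that are not bumpy.

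Our approach is modeled on Song's proof of Yau's conjecture \cite{So}, which builds on \cite{Gr,Gu,MN}. From it we take the cutting of $M$ along stable surfaces, the addition of cylindrical ends, and an arithmetic argument for the resulting widths. For Theorem~\ref{thm2} we differentiate the widths with respect to the metric, as in \cite{MNS,SZ}. These works use Almgren-Pitts theory, which does not control topology. The new ingredient is a $p$-parameter sweepout of the manifold with ends in which every slice of nearly maximal area has genus bounded \emph{independently of $p$}. We discard the other slices and apply the relative Simon-Smith theory to what remains.

In section \ref{sect2} we construct these sweepouts. In section \ref{sect3} we use them to find the sequence $\Sigma_n$ of Theorem~\ref{thm1}. In section \ref{sect4} we study the limit, prove Theorem~\ref{thm2}, and show that non-proper limits occur at any strictly stable sphere after an arbitrarily small change of the metric.

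\section{Preliminaries}\label{sect1}

Throughout, $M$ is closed, connected and orientable. If $S$ is a minimal sphere or projective plane, let $\hat S$ be $S$ or its double cover, respectively. Cutting $M$ along $S$ produces two copies or one copy of $\hat S$ as boundary; these are the \emph{sides} of $S$. Following \cite{So}, we call a minimal boundary component \emph{contracting} (or \emph{expanding}) if it has a foliated collar whose other leaves have nonzero mean curvature vector pointing towards (or away from) the boundary.

The first eigenfunction of the Jacobi operator shows that the sides of $S$ are contracting if $\hat S$ is strictly stable, and expanding if $\hat S$ is unstable. In the remaining case, the implicit function theorem gives a foliation in which the mean curvature of each leaf is a multiple of this eigenfunction. Therefore, if $M$ has only finitely many minimal spheres, every side is contracting or expanding.

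A \emph{cell} is a component $N$ of $M$ cut along finitely many disjoint minimal spheres and projective planes, such that $\partial N\neq\emptyset$ and all the components $\Gamma_1,\dots,\Gamma_k$ of $\partial N$ are contracting. Given a cell, we normalize so that $1=|\Gamma_1|\ge|\Gamma_i|$. By Moser's theorem we can identify each $\Gamma_i$ with $\S^2\subset\R^3$ so that its area measure is $|\Gamma_i|\mu$, where $\mu$ is the round probability measure. Using the orthogonal trajectories of the foliation, we parametrize a collar by $(x,s)\in\partial N\times[-1,0]$, with $\partial N=\{s=0\}$ and
$$g=\psi_s^2(x)\,ds^2+h_s .$$
Let $N^0$ be the complement of this collar.

We now attach long capped ends to $N$. Let $\tau=0$ on $(-\infty,0]$, $\tau=1$ on $[1,\infty)$, and $\tau(s)=e^{-1/s}/(e^{-1/s}+e^{-1/(1-s)})$ in between. Fix $c_0>0$ with $c_0<\psi_0$ and $c_0^2g_{\S^2}<h_0$. Let $M_L$ be the closed manifold obtained from $N\cup(\partial N\times[0,L+1))$ by adding a tip to each end. Let $g_L$ be the continuous metric equal to $g$ on $N$ and to
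$$\big(1-\tau(2s-2L)\big)(\psi_0^2ds^2+h_0)+\tau(2s-2L)\,c_0^2\big(ds^2+(L+1-s)^2g_{\S^2}\big)$$
on the ends. There it is bounded above by the \emph{cylindrical metric} $\psi_0^2ds^2+h_0$, with equality for $s\le L$. Areas in $M_L$ refer to $g_L$ unless another metric is named.

We approximate $g_L$ uniformly by smooth metrics $g_{L,\epsilon}$. First replace $\psi_s,h_s$ by $\psi_{s'},h_{s'}$, where $s'(s)$ is smooth, equals $s$ for $s\le-2\epsilon$, vanishes for $s\ge0$, and has derivative in $[0,2]$. Then multiply the metric by a smooth function of $s$ that is $\epsilon$-close to $1$ in $C^2$, equals $1$ for $s\le-3\epsilon$, has negative derivative on $(-3\epsilon,L+\frac12)$, and is constant afterwards.

Let $-H$ be the logarithmic $s$-derivative of the area element of the level spheres of $g_{L,\epsilon}$. Then $H>0$ for $-1\le s<L+1$. By the maximum principle at the minimum of $s$, every minimal surface in $(M_L,g_{L,\epsilon})$ meets $N^0$. The same is true in $(\inte N,g)$. For a surface $\Sigma$ with unit normal $\vec n$, set $\xi=1-\langle\vec n,\partial_s/|\partial_s|\rangle^2$. The divergence of $\partial_s$ along $\Sigma$ is half the trace over $T\Sigma$ of the $s$-derivative of the metric. So, for $-1\le s\le L$ and any function $\chi(s)\ge0$,
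\begin{equation}\label{div}
\big|\Div_\Sigma(\chi\partial_s)-\chi'\xi+\chi H\big|\le C_1\chi\xi,\qquad H\le C_1(s_-+\epsilon),
\end{equation}
where $s_-=\max(-s,0)$ and $C_1$ does not depend on $\epsilon$. The second inequality holds because $\partial N$ is minimal.

As in \cite{So}, minimal surfaces of bounded area do not enter the ends:

\begin{lemma}\label{confine}
For each $A$ there is $L_0(A)$, depending only on $A$ and the cylindrical metric, such that if $L\ge L_0(A)$ and $\epsilon$ is sufficiently small, then every minimal surface in $(M_L,g_{L,\epsilon})$ of area at most $A$ is a minimal surface of $(\inte N,g)$.
\end{lemma}

The proof uses the maximum principle of Solomon and White \cite{SW}:

\begin{theorem}\label{SW}
If the support of a stationary $2$-varifold in a $3$-manifold lies on one side of a smooth connected minimal surface and touches it, then the support contains that surface.
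\end{theorem}

\begin{proof}[Proof of Lemma~\ref{confine}]
The surfaces in question are connected and meet $N^0$. By the monotonicity formula, they stay in $\{s<L\}$ once $L\ge L_0(A)$. Suppose that $\epsilon_n\to0$ and that such surfaces $\Sigma_n$ meet $\{s\ge-3\epsilon_n\}$. A subsequence converges in $\inte N$ to a stationary varifold $\mathcal V$ of finite mass, whose support accumulates on $\partial N$. Let $m(a)=\|\mathcal V\|(\{-a<s<0\})$, so that $m(a)\to0$ as $a\to0$.

Take $\chi=(e^{C_1(s+a)}-1)_+$, for which $\chi'-C_1\chi=C_1$ on $\{s>-a\}$. The first variation formula and \eqref{div} give
$$\int_{\Sigma_n\cap\{s>-a\}}\xi\le\int_{\Sigma_n}\chi\,(s_-+\epsilon_n).$$
Since $\chi s_-$ is continuous and vanishes for $s\ge0$, in the limit
$$\int_{\{-a<s<0\}}\xi\,d\mathcal V\le C'a^2m(a).$$
Extend $N$ slightly past its boundary, and regard $\mathcal V$ as a varifold in the extension that gives no mass to $\partial N$. Let $Y$ be a smooth vector field. Let $\zeta(s)$ equal $1$ for $s\le-a$ and $0$ for $s\ge-a/2$, with $|\zeta'|\le4/a$. Testing with $\zeta Y$ and using the Cauchy-Schwarz inequality, we get
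$$\Big|\int\zeta\Div Y\,d\mathcal V\Big|\le\frac{C''}a\int_{\{-a<s<0\}}\xi^{1/2}\,d\mathcal V=O(m(a)).$$
Thus $\mathcal V$ is stationary in the extension. By Theorem~\ref{SW} its support contains some $\Gamma_i$. Its density is at least one on its support in $\inte N$, and hence on $\Gamma_i$ by upper semicontinuity. This forces $\|\mathcal V\|(\Gamma_i)>0$, a contradiction.
\end{proof}

We next recall the min-max theory, in the form given by Chu and Li \cite[\S2]{ChL}. A \emph{punctate surface} is a closed set of finite positive area that is a smooth orientable embedded surface away from a finite set and that, apart from its isolated points, is the common boundary of two complementary open \emph{regions}. It may be disconnected, and its genus is the total genus of its smooth part. A \emph{family} $\Phi$ assigns a punctate surface to each point of a finite complex $X$ so that:
\begin{enumerate}
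\item $|\Phi(x)|$ is continuous;
\item every neighborhood of $\Phi(x_0)$ contains $\Phi(x)$ for $x$ near $x_0$;
\item as $x\to x_0$, $\Phi(x)\to\Phi(x_0)$ smoothly away from a finite subset of $\Phi(x_0)$, whose cardinality is bounded independently of $x_0$.
\end{enumerate}
Given a subcomplex $Z\subset X$, a family is \emph{homotopic} to $\Phi$ if it has the form $\Psi_{1,x}(\Phi(x))$, where the diffeomorphisms $\Psi_{t,x}$ depend continuously on $(t,x)\in[0,1]\times X$ and are the identity when $t=0$ or $x\in Z$. The \emph{width} is the infimum of the maximal area over these families. The following theorem is \cite[Theorem 2.21]{ChL}; the genus bound and the parity statement are due to Ketover \cite[Theorem 1.2]{Ke}.

\begin{theorem}\label{minmax}
Let $\Phi$ be a family of genus at most $G$ in a closed orientable $3$-manifold with a smooth metric. If its width is positive and larger than all the areas over $Z$, then it equals $\sum m_i|\Sigma_i|$ for disjoint minimal surfaces $\Sigma_i$ and positive integers $m_i$. The multiplicity $m_i$ is even when $\Sigma_i$ is non-orientable, and
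\begin{equation}\label{genus}
\sum_{\text{orientable}}m_i\gen(\Sigma_i)+\frac12\sum_{\text{non-orientable}}m_i(\gen(\Sigma_i)-1)\le G.
\end{equation}
\end{theorem}

To choose a good cell we will use two minimization results. The first is due to Meeks and Yau \cite{MY}. The second is contained in the work of Meeks, Simon and Yau \cite[Theorem 1, Remark 3.27 and \S6]{MSY}.

\begin{theorem}\label{minimize}
(a) If $\pi_2(M)\ne0$, there is a sphere of least area among homotopically nontrivial maps $\S^2\to M$, and it is embedded or double covers an embedded projective plane.

(b) Let $W$ be a compact orientable $3$-manifold with minimal boundary. Every embedded sphere $S\subset\inte W$ is homologous mod $2$ to a (possibly empty) sum of minimal spheres in $W$ of total area at most $|S|$. These may include components of $\partial W$.
\end{theorem}

For the index we will use the results of Chodosh, Ketover and Maximo \cite[Theorems 1.3 and 1.17, Corollary 1.19]{CKM}:

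\begin{theorem}\label{CKM}
Let $\Sigma_n\subset(M,g)$ be minimal surfaces of bounded index. If $g$ has positive scalar curvature, their areas are bounded. In general, a subsequence converges away from finitely many points to a smooth minimal lamination of $M$. Moreover, there are closed embedded surfaces $\tilde\Sigma_n$, with bounded curvature and boundedly many components, that converge locally smoothly to this lamination and for which $|\Sigma_n\backslash\tilde\Sigma_n|$ is bounded.
\end{theorem}

Finally, \emph{definable} will mean definable in the real field with the exponential function, which is o-minimal \cite{Wi}. Semialgebraic functions and $\tau$ are definable. We use the dimension theory of definable sets and the fact that a definable family of sets has finitely many homeomorphism types \cite{vdD}. In particular its members have bounded Betti numbers, and its finite members have bounded cardinality. By Crofton's formula, its members of dimension at most $j$ have $j$-dimensional measure $O(r^j)$ in balls of radius $r$.

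\section{The sweepouts of bounded genus}\label{sect2}

Fix a cell $N$. For $T\ge2$, the manifold $M_{pT}$ contains the disjoint slabs
$$P_j=\Gamma_1\times\big((j-1)T+1,\;jT\big),\qquad j=1,\dots,p.$$
If $E$ is one of the regions of a punctate surface $S$, let $V_j(E)$ be the average of $2\cdot1_E-1$ over $P_j$ with respect to $d\mu\,ds$, and let $V=(V_1,\dots,V_p)$.

\begin{lemma}\label{slab}
For $0<\delta\le\frac18$ there is $T_0(\delta)$, depending only on $\delta$ and the cylindrical metric, such that if $T\ge T_0(\delta)$ and $|V_j(E)|\le\frac12$, then $|S\cap P_j|\ge1-\delta$.
\end{lemma}

\begin{proof}
We may assume $|S\cap P_j|\le1$. Let $m(s)=\mu\{x:(x,s)\in E\}$. By the isoperimetric inequality on $\Gamma_1$ and the coarea formula, the integral of $\min(m,1-m)$ over the slab is bounded independently of $T$. The average of $m$ lies in $[\frac14,\frac34]$. So for large $T$ there is a level with $m<\delta/2$ and another with $m>1-\delta/2$. The vertical segment between these levels meets $S$ for a set of $x$ of measure at least $1-\delta$, and the projection to $\Gamma_1$ does not increase area.
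\end{proof}

For a family $\Phi$ on $(X,Z)$ in $M_{pT}$, the pairs $(x,E)$ with $E$ a region of $\Phi(x)$ form a double cover $(\tilde X,\tilde Z)$. The map $V:\tilde X\to\R^p$ is continuous, and it is odd under the deck transformation. We say that $\Phi$ is \emph{$p$-essential} if every odd continuous map $\tilde X\to\R^p$ that agrees with $V$ on $\tilde Z$ has a zero. This property passes to homotopic families. By Lemma~\ref{slab}, a $p$-essential family has width at least $p(1-\delta)$ when $T\ge T_0(\delta)$.

\begin{proposition}\label{family}
There are constants $G$ and $C$ with the following property. For every large $p$, every $\delta\le\frac1{8p}$ and every $T\ge T_0(\delta)$, there is a $p$-essential family $\Phi$ of genus at most $G$ in $M_{pT}$ with
$$|\Phi|\le p+C\ \text{ and }\ |\Phi\cap N|\le C\ \text{ on }X,\qquad|\Phi|\le p-1\ \text{ on }Z.$$
The constants depend only on the manifold $N$ with its collar coordinates and on an upper bound for $g$ in terms of a fixed metric on $N$.
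\end{proposition}

The idea is to move $p$ parallel spheres along the ends. When two of them collide, we cancel them by opening a round hole, alternately at the north and south poles. Any number of such holes can be open at once without creating genus. For the family to close up, a hole must eventually stop being round, but we let this happen only after a definite area has been lost. Area is also lost when many spheres are pushed into $N$, because $N$ has much cheaper sweepouts than the ends. So a slice of area close to $p$ is complicated in only a bounded number of places.

Our surfaces will be zero sets of functions, and two lemmas will let us perturb them. A \emph{singular zero} of $f$ is a point where $f=0$ and $df=0$. For a tuple of polynomials $R=(R_0,\dots,R_K)$ and $w\in\R^{K+1}$, we write $R_w=\sum w_iR_i$.

\begin{lemma}\label{generic}
Let $B$ be a definable smooth $3$-manifold in a Euclidean space. Let $f_y$ and $\rho_y>0$, $y\in Y$, be definable families of smooth functions on $B$, and let $w:Y\to\R^{K+1}\backslash\{0\}$ be definable. Then for almost every tuple $R$ of polynomials of degree at most $2\dim Y+1$, each function $f_y+\rho_yR_{w(y)}$ has at most $\dim Y$ singular zeros.
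\end{lemma}

\begin{proof}
Let $n=\dim Y+1$. Polynomials of degree at most $2n-1$ realize arbitrary $1$-jets at $n$ distinct points. So, for fixed $y$, asking $n$ given points to be singular zeros imposes $4n$ independent affine conditions on $R$. The choice of $y$ and of the points has dimension $\dim Y+3n<4n$. Hence the exceptional tuples form a definable set of positive codimension.
\end{proof}

For a function $f$ on $\S^2\times I$, where $I$ is an interval, set
$$\Pi(f,I)=\int_{\S^2}\#\{\sigma\in I:f(x,\sigma)=0\}\,d\mu(x).$$

\begin{lemma}\label{semicont}
Let $\varphi,\varphi'$ be nonzero analytic functions on $\S^2$. Let $f_n$ be members of one definable family of smooth functions on $\S^2\times[0,1]$, each with finitely many singular zeros, that converge in $C^1$ to $(1-\tau(\sigma))\varphi+\tau(\sigma)\varphi'$. Then $\limsup\Pi(f_n,[0,1])\le\mu\{\varphi\varphi'<0\}$.
\end{lemma}

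\begin{proof}
For almost every $x$ we have $\varphi(x)\varphi'(x)\neq0$. The limit function then has one simple zero over $x$ if this product is negative and none otherwise, and the same is true of $f_n$ for large $n$. The integrands are finite almost everywhere, and hence uniformly bounded almost everywhere by definability. The claim follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{family}]
We first work on $N\cup(\partial N\times[0,\Lambda])$, with coordinate $\sigma$ on the cylinders and $\Lambda$ large. Afterwards we compress the cylinders into the ends of $M_{pT}$. The constants and polynomials chosen in Steps 1 to 4 do not depend on $p$, $T$ or $\Lambda$.

\smallskip
\emph{Step 1: functions on $N$.} By the Nash-Tognoli theorem \cite[Chapter 14]{BCR}, we can identify $M_1\supset N\cup(\partial N\times[0,1])$ with a nonsingular real algebraic set in a Euclidean space. Equally oriented embeddings of $k$ disjoint balls are ambient isotopic, so we can assume that the coordinates $(x,\sigma)$ are analytic and semialgebraic. Choose linear functions $y_1,y_2$ whose differentials are independent somewhere on each $\Gamma_i$. Let $Q=(Q_0,\dots,Q_K)$ list the monomials in $y_1,y_2$ of degree at most $d$, so that $K+1=(d+1)(d+2)/2$. From now on $w$ satisfies $\sum|w_i|=1$. No $Q_w$ vanishes identically on any $\Gamma_i$.

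There is $C_0$, independent of $d$, such that
\begin{equation}\label{core}
|\{Q_w+R_w=0\}\cap N|\le C_0d\quad\text{for all }w
\end{equation}
whenever $R$ is sufficiently small among the tuples of any given degree. Indeed, almost every affine subspace of codimension two meets $M_1$ in a smooth curve on which, by B\'ezout's theorem, $Q_w$ has at most $d\cdot\deg M_1$ zeros counted with multiplicity. By Rolle's theorem, functions converging smoothly to $Q_w$ eventually have no more zeros than this on the curve. Crofton's formula, dominated convergence and compactness in $w$ now give \eqref{core}. We set $C=C_0d+2k+1$ and fix $d$ so large that
\begin{equation}\label{K}
K\ge C+2.
\end{equation}
We assume that $p>K+2$.

\smallskip
\emph{Step 2: the parameters.} Let $\sigma_i=K+2+(i-1)\Lambda$. For $v=(v_0,\dots,v_p)\in\R^{p+1}$, let $u_j$ be the point of $[-2,2]$ closest to $v_j$, and let $l_j=|v_j-u_j|$. The set
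$$\mathcal S=\{v:l_0+\dots+l_p=\sigma_{k+1}-p\}$$
is the boundary of a centrally symmetric convex polytope, and so it is a $p$-sphere. Each $v\in\mathcal S$ divides $[0,\sigma_{k+1}]$ into \emph{layers} $J_j=[b_j,b_j+l_j]$, $0\le j\le p$, and \emph{transitions} $I_j=[b_j-1,b_j]$, $1\le j\le p$, where $b_0=0$ and $b_{j+1}=b_j+l_j+1$. A layer is a single point unless $|u_j|=2$. On the set
$$D=\{v\in\mathcal S:l_0+\dots+l_K\ge1\}$$
we define an odd continuous map $v\mapsto w$, with $\sum|w_i|=1$, by
$$w_i=\sgn(v_i)\big(\min(1,l_0+\dots+l_i)-\min(1,l_0+\dots+l_{i-1})\big),\qquad0\le i\le K.$$

\smallskip
\emph{Step 3: functions on the cylinder.} Let $\alpha(u)$ be the point of $[-1,1]$ closest to $2u$, and let $\beta=1-|\alpha|$. For $v\in D$ and $x\in\S^2$, define
$$q_w(x)=x_1\sum_{i=0}^Kw_ix_2^i,\qquad\varphi_j(x)=u_j-(-1)^j\alpha(u_j)x_3+\beta(u_j)q_w(x).$$
We call the $j$-th layer \emph{round} if $|u_j|\ge\frac12$. In this case $\varphi_j=\sgn(u_j)(|u_j|-(-1)^jx_3)$. Consecutive functions have the following properties.
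\begin{enumerate}
\item[(a)] If both layers are round, $\varphi_{j-1}$ and $\varphi_j$ have no common zero.
\item[(b)] No convex combination of $\varphi_{j-1}$ and $\varphi_j$ vanishes identically.
\item[(c)] If $\min(|u_{j-1}|,|u_j|)\le\frac12$, then $\varphi_{j-1}\varphi_j>0$ somewhere.
\end{enumerate}
For (a), the zeros lie in opposite open hemispheres. For (b), suppose that a combination vanishes. Its part odd in $x_1$ shows that the layers with positive weight are round. The coefficient of $x_3$ then shows that both weights are positive and that $u_{j-1},u_j$ have the same sign. So the constant term is not zero.

For (c), note that $q_w$ vanishes at the poles and at $e=(0,1,0)$, and takes both signs in every neighborhood of $e$. If $u_{j-1}=u_j=0$, the product is $q_w^2$. If just one of them is zero, one factor is $q_w$ and the other is nonzero at $e$. If neither is zero, take $i\in\{j-1,j\}$ with $|u_i|\le\frac12$ and compare $e$ with the pole where $(-1)^ix_3=1$. At these points $\varphi_i$ takes the values $u_i$ and $-u_i$, while the other factor has the same nonzero sign at both. This proves (c).

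The functions $\theta_j(\sigma)=\tau(\sigma-b_j+1)-\tau(\sigma-b_j-l_j)$ form a partition of unity on $[0,\sigma_{k+1}]$. Define
$$F_v(x,\sigma)=\sum_{j=0}^p\theta_j(\sigma)\Big(\varphi_j(x)+\beta(u_j)R^{[j]}_w(x,\sigma-b_j)\Big),$$
where $[j]$ is the parity of $j$ and $R^0,R^1$ are small tuples of polynomials. Over an interval of length one at most three terms contribute. So, after translation, the restrictions of $F_v$ to such intervals lie in one definable family, independent of $p$ and $\Lambda$, and they are bounded in $C^2$.

We choose $R^0,R^1$ as follows. If the $j$-th layer is not round, then on $\{|\sigma-b_j|<1\}$ the coefficient $\theta_j\beta(u_j)$ is positive, and $F_v$ is determined up to translation by $[j],w,u_{j-1},u_j,u_{j+1}$. Apply Lemma~\ref{generic} to each parity with the other tuple fixed, and use Fubini's theorem. For almost every pair $R^0,R^1$ of a fixed degree, we find that $F_v$ has boundedly many singular zeros on each such set. In the interior of a transition between round layers, a singular zero would be a common zero of $\varphi_{j-1}$ and $\varphi_j$, which (a) excludes. On a round layer there is at most one singular zero, at a pole when $|u_j|=1$. Hence $F_v$ has $O(p)$ singular zeros.

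By (b) and compactness, if $R^0,R^1$ are small then the polynomials $F_v(\cdot,\sigma)$ are bounded away from zero in $C^0(\S^2)$. By (c), Lemma~\ref{semicont} and compactness, there is also $c>0$ such that, for small $R^0,R^1$ as above,
\begin{equation}\label{loss}
\Pi(F_v,I_j)\le1-c\quad\text{unless the layers $j-1$ and $j$ are both round.}
\end{equation}
We fix such $R^0,R^1$. When both layers are round, $F_v$ is monotone in $\sigma$ on $I_j$, and $\Pi(F_v,I_j)\le1$.

\smallskip
\emph{Step 4: joining the pieces.} Let $0<\kappa<1$. Let $\rho=1$ on $N$ and $\rho=1-\tau(\sigma/\kappa)$ on the cylinders. Define $f_v=Q_w+R_w$ on $N$, and
$$f_v=\rho\,(Q_w+R_w)+(1-\rho)\,F_v(x,\sigma_i+\sigma)\quad\text{on }\Gamma_i\times[0,\Lambda].$$
This function is smooth, depends continuously on $v\in D$, and satisfies $f_{-v}=-f_v$. On $N_\kappa=N\cup\{\sigma<\kappa\}$ we have $\rho>0$, and $f_v$ depends on a bounded number of parameters. By Lemma~\ref{generic}, for almost every $R$ of a fixed degree, all the $f_v$ have boundedly many singular zeros in $N_\kappa$. Outside $N_\kappa$ the singular zeros are those of $F_v$.

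Rescale $[0,\kappa]$ to $[0,1]$ and let $\kappa$ and $R$ tend to zero, with arbitrary $v$. Every subsequential limit of $f_v$ has the form considered in Lemma~\ref{semicont}. We can therefore fix $\kappa$ and $R$ so that \eqref{core} holds and $\Pi(f_v,[0,\kappa])\le2$ on each cylinder.

\smallskip
\emph{Step 5: the area.} Let $L=pT$ and $\eta=(L+1)/\Lambda$. Map each cylinder $\Gamma_i\times[0,\Lambda)$ onto the corresponding end of $M_L$ by a diffeomorphism $s=s(\sigma)$, with $s=\sigma$ near $0$ and $s=\eta\sigma$ for $\sigma\ge1$. Let $\Phi(v)$ be the image of $\{f_v=0\}$ together with the tips. Its regions are given by the sign of $f_v$.

Condition (2) in the definition of a family is clear, and condition (3) follows from the implicit function theorem. By definability, the area of $\Phi(v)$ in a small ball is small uniformly in $v$, also at the tips. Hence the area is continuous.

Since $g_L$ is at most the cylindrical metric, the area and coarea formulas bound the area of $\Phi(v)$ in the $i$-th end by
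$$|\Gamma_i|\,\Pi(f_v,[0,\Lambda))+\max\psi_0\int\operatorname{length}_{h_0}\big(\Phi(v)\cap(\Gamma_i\times\{s\})\big)\,ds .$$
The lengths are bounded for almost every $s$, independently of $\Lambda$. They vanish unless $\sigma\le1$ or $\sigma_i+\sigma$ lies in a transition, and these levels have total $s$-measure at most $(k+p)\eta$. We take $\Lambda$ so large that the length terms add up to at most $1$ and $p\eta\le\frac14$. Then $|\Phi(v)\cap N|\le C$ and
\begin{equation}\label{area}
|\Phi(v)|\le C+\sum_{I_j\not\subset[0,\sigma_1]}\Pi(F_v,I_j)\le C+p.
\end{equation}
On the boundary of $D$ in $\mathcal S$ we have $l_0+\dots+l_K=1$, so $I_1,\dots,I_{K+1}\subset[0,\sigma_1]$. There \eqref{K} and \eqref{area} give $|\Phi(v)|\le p-3$.

Take a symmetric triangulation of $(\mathcal S,D)$ so fine that the area varies by less than $1$ on each simplex of $D$. Let $\tilde X$ be the union of the closed simplices of $D$ that meet $\{|\Phi|\ge p-1\}$, and let $\tilde Z$ be its boundary in $\mathcal S$. Then $|\Phi|>p-2$ on $\tilde X$, so $\tilde X\subset\inte D$. Also $|\Phi|<p-1$ on $\tilde Z\cup(D\backslash\tilde X)$. Let $(X,Z)$ be the quotient by $v\mapsto-v$. The family $\Phi$ on $(X,Z)$ satisfies the required area bounds, and its double cover is $(\tilde X,\tilde Z)$.

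\smallskip
\emph{Step 6: the genus.} Let $v\in\tilde X$. By \eqref{loss} and \eqref{area}, fewer than $(C+2)/c$ transitions are adjacent to a layer that is not round. So the number of these layers is bounded independently of $p$. Let $B$ be the union of $N_\kappa$ and the parts of the cylinders where $|\sigma_i+\sigma-b_j|<1$ for one of them. The set $B$ and the function $f_v|_B$ are given by fixed definable formulas in a bounded number of real parameters. Therefore the smooth part of $\{f_v=0\}\cap B$ has bounded Betti numbers, and hence bounded genus.

On every level outside $B$, the function $f_v$ is a nonzero affine function of $x_3$. Its zero set on that level is empty, a pole, or one circle along which the surface crosses the level transversally. So, outside $\overline B$, each component of the smooth part is a surface of revolution whose profile curve meets each level at most once, and it has genus zero. The boundary of $B$ consists of boundedly many levels, and cutting along a circle lowers the genus by at most one. Thus the genus of $\Phi(v)$ is at most a constant $G$ independent of $p$, $T$ and $\Lambda$.

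\smallskip
\emph{Step 7: the family is essential.} For any $v\in\mathcal S$, let $e_v$ be the function equal to $\sgn(v_j)$ on $J_j$ and to $0$ elsewhere. Let $V^0_j(v)$ be the average of $e_v(\sigma_1+s/\eta)$ over $P_j$. The map $V^0:\mathcal S\to\R^p$ is odd and continuous. The transitions fill at most a quarter of each slab, so $|V-V^0|_\infty\le\frac14$ on $D$.

If $|V^0(v)|_\infty\le\frac12$, then every slab meets layers of both signs and so contains a transition. This accounts for all $p$ transitions. In particular $I_1$ lies beyond $\sigma_1$, so $l_0>1$ and $v\in D$. Now extend $V-V^0$ from $D$ to an odd continuous map $\mathcal S\to[-\frac14,\frac14]^p$. This extends $V$ to an odd map on $\mathcal S$ with no zeros outside $D$. By Lemma~\ref{slab} it has no zeros in $D\backslash\tilde X$ either.

If some nowhere zero odd map on $\tilde X$ agreed with $V$ on $\tilde Z$, the two maps would combine to a nowhere zero odd map $\mathcal S\to\R^p$. This is impossible by the Borsuk-Ulam theorem.

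Finally, the metric entered the choice of $G$ and $C$ only through the constant $C_0$ in \eqref{core}. This gives the last assertion of the proposition.
\end{proof}

\section{The sequence of embedded minimal surfaces $\{\Sigma_n\}$}\label{sect3}

We first check that the widths of essential families are realized inside $N$.

\begin{lemma}\label{realize}
Let $\delta\le\frac1{8p}$ and $T\ge\max(T_0(\delta),L_0(A+1))$. Let $\Phi$ be a $p$-essential family of genus at most $G$ in $M_{pT}$, with area at most $A$ on $X$ and at most $p-\frac12$ on $Z$. Then for all small $\epsilon$, its width with respect to $g_{pT,\epsilon}$ is a sum $\sum m_i|\Sigma_i|$ as in Theorem~\ref{minmax}, where the $\Sigma_i$ are minimal surfaces in $(\inte N,g)$. As $\epsilon\to0$, these widths converge to the width with respect to $g_{pT}$, which is at least $p-\frac18$.
\end{lemma}

\begin{proof}
The last sentence follows from the uniform convergence of the metrics and Lemma~\ref{slab}. So Theorem~\ref{minmax} applies for small $\epsilon$, and Lemma~\ref{confine} places the surfaces in $\inte N$.
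\end{proof}

Next we show that giving up one parameter saves the area of one sphere. This is a Lusternik-Schnirelmann argument, arranged so that the genus is preserved.

\begin{lemma}\label{descent}
Let $p\ge2$ and $T\ge T_0(\delta)$, and let $\Phi$ be a $p$-essential family on $(X,Z)$ in $M_{pT}$. After subdividing $X$, there are a subcomplex $X'$ and a $(p-1)$-essential family $\Phi'$ on $(X',Z\cap X')$ in $M_{(p-1)T}$ such that $\Phi'(x)$ has the same genus as $\Phi(x)$ and
$$|\Phi'(x)|\le|\Phi(x)|-1+2\delta\quad\text{for }x\in X'.$$
\end{lemma}

\begin{proof}
Let $L=(p-1)T$. Define a diffeomorphism $\Theta:M_{pT}\to M_L$ to be the identity on $N$ and $(x,s)\mapsto(x,\vartheta(s))$ on the ends, where $\vartheta(s)=s$ for $s\le L+1-\delta$, $0<\vartheta'\le1$, and $\vartheta$ is affine near the tips. For $s>L+1-\delta$ we have $L+1-\vartheta(s)\le\min(\delta,pT+1-s)$. The formula for $g_L$ then shows that $\Theta$ is $1$-Lipschitz, and that on $P_p$ it multiplies lengths tangent to the levels by at most $\delta$. Every $2$-plane contains such a direction, so $\Theta$ multiplies areas in $P_p$ by at most $\delta$.

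Choose $X'$ with $\{V_p=0\}\subset X'\subset\{|V_p|\le\frac12\}$, and let $\Phi'=\Theta\circ\Phi|_{X'}$. By Lemma~\ref{slab}, the area drops by at least $(1-\delta)^2$. The functions $V'=(V_1,\dots,V_{p-1})$ are unchanged. Suppose that $U:\tilde X'\to\R^{p-1}$ is odd, nowhere zero, and equal to $V'$ on $\tilde Z\cap\tilde X'$. Extend it by $V'$ to $\tilde Z$, and then to an odd continuous map on $\tilde X$. The map $(U,V_p)$ agrees with $V$ on $\tilde Z$ and has no zero, which is a contradiction.
\end{proof}

In \eqref{genus}, only spheres and projective planes can have large multiplicity. The next two lemmas will show that their multiples cannot account for all the widths. They are versions of the cutting procedure and the arithmetic lemma of \cite{So}.

\begin{lemma}\label{cell}
Suppose that $(M,g)$ is as in Theorem~\ref{thm1} and has finitely many minimal spheres and projective planes. Then there is a cell $N$ such that every minimal sphere or projective plane $S\subset\inte N$ meets all minimal surfaces in $\inte N$ and satisfies $|\hat S|>|\Gamma_1|$.
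\end{lemma}

\begin{proof}
Every side is contracting or expanding. The sides of the surface in Theorem~\ref{minimize}(a) cannot be expanding, so under each of the hypotheses there is a cell. There are only finitely many cells, and we take one, $N$, whose interior is minimal under inclusion. Then no minimal sphere or projective plane in $\inte N$ has all its sides contracting.

Let $W$ be $N$, or a component of $N$ cut along disjoint interior minimal surfaces. We claim that every embedded sphere $S'\subset\inte W$ is homologous mod $2$ to a sum of contracting boundary spheres of $W$ of total area at most $|S'|$. By Theorem~\ref{minimize}(b) and finiteness, there is a sum of minimal spheres of least area in this class, and its area is at most $|S'|$. If one of the spheres had an expanding side in $W$, we could push it to that side and apply Theorem~\ref{minimize}(b) to lower the area. So all their sides in $W$ are contracting, and none of them is interior. This proves the claim.

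Taking $W=N$, we see that every embedded sphere in $\inte N$ separates $N$. If a minimal one had a contracting side, the component on that side would be a smaller cell. So all sides of all minimal spheres and projective planes in $\inte N$ are expanding.

Now let $S$ be one of these surfaces, and let $\Sigma\subset\inte N$ be empty or a minimal surface disjoint from $S$. Let $W$ be a component of $N$ cut along $S\cup\Sigma$ with a side $\hat S$ of $S$ in its boundary. Push $\hat S$ into $W$ and apply the claim. We find that $\hat S$ is homologous to a sum of components of $\partial N$ of total area less than $|\hat S|$. The only nontrivial relation mod $2$ among the components of $\partial W$ is that their sum is zero. Therefore
$$\partial W\backslash\hat S\subset\partial N\qquad\text{and}\qquad|\partial W\backslash\hat S|<|\hat S|.$$
If $\Sigma\neq\emptyset$, we can choose $W$ adjacent to both $S$ and $\Sigma$, contradicting the inclusion. If $\Sigma=\emptyset$, we can choose $W\supset\Gamma_1$, and the inequality gives $|\Gamma_1|<|\hat S|$.
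\end{proof}

\begin{lemma}\label{arith}
Let $\mathcal A$ be the union of finitely many sets $a_i\Z$ with $a_i>1$, and let $C>0$. There is an upper bound for the length of a sequence $\omega_p\in\mathcal A$, indexed by consecutive integers, with $\omega_p\ge\omega_{p-1}+1$ and $|\omega_p-p|\le C$.
\end{lemma}

\begin{proof}
Suppose not. Since $\omega_p-p$ is monotone and bounded, we can find arbitrarily long stretches on which it varies arbitrarily little. This gives numbers $y_n$ with $\operatorname{dist}(y_n+j,\mathcal A)\to0$ for every $j\in\Z$. Let $b$ be the product of the numerators, in lowest terms, of the rational $a_i$. After passing to a subsequence, $y_n$ converges modulo each $a_i$, and converges to some $y$ modulo $b$. So each $j$ has an $i$ with $\operatorname{dist}(y_n+j,a_i\Z)\to0$.

An irrational $a_i$ can serve at most one $j$. A rational $a_i$ serves $j$ exactly when $y+j\in a_i\Z$, and this condition has period $b$ in $j$. Hence the rational $a_i$ serve every $j$. In particular $y$ is rational, say $y=e/f$ in lowest terms. Let $j$ be the product of the primes that divide $b$ but not $e$. Then $e+fj$ is prime to $b$. But $y+j\in a_i\Z$ implies that the numerator of $a_i$ divides $e+fj$. That numerator must be $1$, contradicting $a_i>1$.
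\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Suppose that both alternatives fail. Take the cell $N$ of Lemma~\ref{cell}, normalized so that $|\Gamma_1|=1$, and the constants $G,C$ of Proposition~\ref{family}. Let $\mathcal A$ be the union of the sets $|\hat S|\Z$ over the minimal spheres and projective planes $S\subset\inte N$. This set is closed and is of the kind considered in Lemma~\ref{arith}.

Consider a sum $\sum m_i|\Sigma_i|$ as in Theorem~\ref{minmax}, with $\Sigma_i\subset\inte N$. If some $\Sigma_i$ is a sphere or projective plane, then by Lemma~\ref{cell} it is the only one, and the sum lies in $\mathcal A$. Otherwise \eqref{genus} gives $\sum m_i\le2G$ and $\gen(\Sigma_i)\le2G+1$. Since (2) fails, the sum is then at most a constant $A_0$.

Fix an integer $p_0>A_0+2$ and a large integer $p_1$. Let $\delta\le\frac1{8p_1}$, and take $T$ as in Lemma~\ref{realize} with $A=p_1+C$. Let $\Phi_{p_1}$ be the family of Proposition~\ref{family}. Given $\Phi_p$, with width $\omega_p$ in $(M_{pT},g_{pT})$, choose a homotopic family of area at most $\omega_p+\delta$ and apply Lemma~\ref{descent} to get $\Phi_{p-1}$. Then
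$$\omega_{p_1}\le p_1+C,\qquad\omega_{p-1}\le\omega_p-1+3\delta.$$
The area of $\Phi_p$ over its distinguished subcomplex is at most $p-1+2\delta(p_1-p)\le p-\frac12$. So Lemma~\ref{realize} shows that $\omega_p\ge p-\frac18$ and $\omega_p\in\mathcal A$ for $p_0\le p\le p_1$. Letting $\delta\to0$ along a subsequence, we obtain a sequence as in Lemma~\ref{arith} of length $p_1-p_0+1$. Since $p_1$ is arbitrary, this is a contradiction.

For a bumpy metric there are only finitely many minimal surfaces of bounded genus and area (see \cite{CM} and \cite[\S1.1]{CKM}), so (1) implies (2). The statement about the index follows from Theorem~\ref{CKM}.
\end{proof}

\section{The limit of the sequence $\Sigma_n$}\label{sect4}

In this section $\Gamma$ is a minimal sphere or projective plane with $\hat\Gamma$ strictly stable, and $N$ is a component of $M$ cut along $\Gamma$. Then $N$ is a cell; let $G$ and $C$ be its constants from Proposition~\ref{family}. Changing the metric in the interior of $N$ changes the widths by an amount that is bounded independently of $p$. We use this to bound the area away from $\Gamma$.

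\begin{theorem}\label{nonproper}
There are metrics arbitrarily $C^\infty$-close to $g$, and equal to $g$ near $\Gamma$, that admit nondegenerate minimal surfaces $\Sigma_n\subset\inte N$ of genus at most $2G+1$ whose areas tend to infinity but are bounded on each compact subset of $M\backslash\Gamma$. A subsequence converges in $M\backslash\Gamma$ to an embedded minimal surface, with multiplicities, which has a noncompact component that is not proper in $M$.
\end{theorem}

\begin{proof}
Let $0\le\zeta\le1$ be a smooth function with compact support in $\inte N$, equal to $1$ on $N^0\cup\{s\le-\frac12\}$. Consider the metrics
$$g^r=(1+\zeta_0+r\zeta)g,\qquad0<r<r_0,$$
where $\zeta_0$ is a small smooth function that vanishes outside $N^0$. We take $r_0$ and $\zeta_0$ so small that the collar is still contracting and $(r_0+\sup|\zeta_0|)C\le\frac12$.

We can choose $\zeta_0$ so that, for almost every $r$, all minimal surfaces in $(\inte N,g^r)$ are nondegenerate. This is White's transversality argument \cite{W91}, used for families of metrics as in \cite[Lemma 2]{MNS}. Perturbations supported in $N^0$ suffice, because each surface meets $N^0$, a nonzero Jacobi field cannot vanish on an open set, and the mean curvature varies by a nonzero multiple of the normal derivative of the perturbation. By the Sard-Smale theorem, for generic $\zeta_0$ the pairs $(r,\Sigma)$ form a $1$-manifold, and by Sard's theorem almost every $r$ is a regular value of its projection.

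The nondegenerate pairs lie on countably many smooth branches $r\mapsto\Sigma(r)$, along which
\begin{equation}\label{deriv}
\frac d{dr}|\Sigma(r)|_{g^r}=\int_{\Sigma(r)}\zeta\,dA_g .
\end{equation}

Fix a large $p$, let $\delta=\frac1{8p}$, and take $T$ as in Lemma~\ref{realize} with $A=p+C+1$. Let $\Phi$ be the family of Proposition~\ref{family}. Since $|\Phi\cap N|\le C$, this family satisfies the hypotheses of Lemma~\ref{realize} for each of the cells $(N,g^r)$, which all have the same ends. Let $\omega(r)$ be its width with respect to $(1+\zeta_0+r\zeta)g_{pT,\epsilon}$. We choose $\epsilon$ so small that $p-1\le\omega(r)\le p+C+1$ for all $r$, and that the conclusion of Lemma~\ref{realize} holds for a set of $r$ of outer measure at least $r_0/2$.

The function $\omega$ is nondecreasing. So, outside a set of measure at most $r_0/3$, it is differentiable and
$$\omega'(r)<B:=3(C+2)/r_0.$$
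There are countably many functions of the form $\sum m_i|\Sigma_i(r)|_{g^r}$ made from branches. The set where $\omega$ agrees with one of them has only countably many isolated points. At its other points the two derivatives agree whenever $\omega'$ exists. By \eqref{deriv}, for a set of $r$ of outer measure at least $r_0/6$ we obtain nondegenerate minimal surfaces $\Sigma_i\subset(\inte N,g^r)$ that satisfy \eqref{genus} and
$$\sum m_i|\Sigma_i|_{g^r}\ge p-1,\qquad\sum m_i\int_{\Sigma_i}\zeta\,dA_g<B.$$
Each $\Sigma_i$ meets $N^0$, so the monotonicity formula and the second inequality bound $\sum m_i$ independently of $p$. Hence some $\Sigma_i$ has area larger than $c'p$, where $c'>0$ is independent of $p$.

Let $E_p$ be the set of $r$ for which $(\inte N,g^r)$ contains a nondegenerate minimal surface of genus at most $2G+1$, with area larger than $c'p$ and $\int\zeta\,dA_g<B$. This set is open and has measure at least $r_0/6$. So some $r$ lies in infinitely many $E_p$. This gives the metric $g^r$ and the sequence $\Sigma_n$, whose area is bounded on $\{\zeta=1\}$.

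To extend this bound, we use the first inequality of \eqref{div}, which also holds for $g^r$ in the collar after increasing $C_1$. For small $a>0$, take $\chi=(e^{-C_1(s+a)}-1)_+$ on $\{s\ge-\frac12\}$, cut off so as to vanish near $s=-1$. Then $\Div_{\Sigma_n}(\chi\partial_s)\le-\chi H$ on $\{s\ge-\frac12\}$. So the integral of $\chi H$ over this part of $\Sigma_n$ is bounded by a multiple of the area in $\{\zeta=1\}$. Since $\chi H$ has a positive lower bound on $\{-\frac12\le s\le-2a\}$, the areas are bounded on compact subsets of $M\backslash\Gamma$.

With local bounds on area and genus, a subsequence converges in $M\backslash\Gamma$ to a smooth, possibly disconnected, minimal surface that is properly embedded in $M\backslash\Gamma$ \cite{W18}. The $\Sigma_n$ are connected, meet $N^0$, and come arbitrarily close to $\Gamma$, so the limit accumulates on $\Gamma$. Its compact components meet $N^0$ and are therefore finite in number. So it has a noncompact component, and this component is not proper in $M$.
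\end{proof}

Theorem~\ref{thm2} now follows by a Baire category argument.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $(g,\Gamma)$ be as above. For $g'$ in an open neighborhood $\mathcal U$ of $g$, the surface $\Gamma$ continues uniquely to a surface $\Gamma_{g'}$ of the same kind. The cell and its collar coordinates can be chosen to vary continuously with $g'$. So, after shrinking $\mathcal U$, one constant $G$ works in Proposition~\ref{family} for all $g'\in\mathcal U$.

Let $\mathcal U_n\subset\mathcal U$ be the set of $g'$ that admit a nondegenerate minimal surface $\Sigma\subset M\backslash\Gamma_{g'}$ of genus at most $2G+1$ with
$$|\Sigma|>n,\qquad\big|\Sigma\cap\{\operatorname{dist}(\cdot,\Gamma_{g'})\ge1/n\}\big|<|\Sigma|/n.$$
This set is open by the implicit function theorem, and it is dense in $\mathcal U$ by Theorem~\ref{nonproper}. The space of pairs $(g,\Gamma)$ is second countable, so countably many such neighborhoods account for all pairs. Remove all the corresponding sets $\mathcal U\backslash\mathcal U_n$ from the set of bumpy metrics. What remains is residual.

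For a metric in this set, every $\Gamma$ in the statement has $\hat\Gamma$ strictly stable, and we obtain a sequence $\Sigma_n$. After passing to a subsequence, its genus is fixed. The areas tend to infinity. Every limit of $\Sigma_n/|\Sigma_n|$ is a stationary varifold of mass one supported in $\Gamma$, so (2) follows from the constancy theorem.

Suppose that a subsequence has bounded index, and take the lamination and the surfaces $\tilde\Sigma_n$ of Theorem~\ref{CKM}. Since $\Sigma_n\cap\Gamma=\emptyset$, no leaf crosses $\Gamma$, and by the maximum principle a leaf that meets $\Gamma$ equals $\Gamma$. So if $x_n\in\tilde\Sigma_n$ tends to $\Gamma$, the intrinsic balls of any fixed radius around $x_n$ converge smoothly into $\Gamma$. Because $\hat\Gamma$ is compact and simply connected, the component through $x_n$ is then a small normal graph over $\hat\Gamma$ for large $n$. It follows that $\Gamma$ has a neighborhood $\Omega$ such that, for large $n$, every component of $\tilde\Sigma_n$ meeting $\Omega$ has area at most $2|\hat\Gamma|$. The number of components and $|\Sigma_n\backslash\tilde\Sigma_n|$ are bounded, so $|\Sigma_n\cap\Omega|$ is bounded. This contradicts (2) and proves (1).

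If a subsequence had bounded curvature in a neighborhood of $\Gamma$, the same argument would show that $\Sigma_n$ itself is a small graph over $\hat\Gamma$, and so has bounded area. This proves (3).
\end{proof}

\end{document}
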